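\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Gisin's Theorem for Genuine Multipartite Nonlocality:\\ Where It Holds and Where It Fails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Genuine multipartite nonlocality is the impossibility of explaining a Bell experiment by splitting the parties into two groups. It has three standard versions, according to whether signalling inside a group is forbidden, allowed forward in time, or unrestricted. In this paper, we determine for which of them Gisin's theorem holds. Every genuinely entangled pure state, with any number of parties and any finite local dimensions, is genuinely nonlocal in the first two senses. This proves conjectures of Bancal, Barrett, Gisin and Pironio and of Chen, Yu, Zhang, Lai and Oh. In the third sense, which is Svetlichny's original one, the statement is false. Most pure states of many qubits have a Svetlichny model for all measurements, and there are such states already for four parties. Both results come from the geometry of the contractions of the state by one-party vectors.
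\end{abstract}

\section{Introduction}

Gisin's theorem says that every entangled pure state of two parties violates a Bell inequality~\cite{Gisin}. It extends to any number of parties~\cite{PR,GG}, but the nonlocality found there may involve just two of them. Svetlichny~\cite{Svet} introduced a notion that involves everyone. A correlation is \emph{bilocal} if it is a mixture of correlations, each of which factors across some cut of the parties into two groups. Otherwise it is \emph{genuinely multipartite nonlocal}. The corresponding property of a pure state, \emph{genuine entanglement}, is that it factors across no cut.

The notion depends on what a group is allowed to do internally. Svetlichny imposes no restriction. In the \emph{time-ordered} model an output may depend only on the settings of group members who have already measured, and in the \emph{no-signalling} model the members cannot signal at all~\cite{BBGP,GWAN}. The three models are successively more restrictive. For each of them one asks whether every genuinely entangled pure state is genuinely nonlocal.

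Bancal, Barrett, Gisin and Pironio~\cite{BBGP} conjectured a positive answer for three parties in the time-ordered model. Chen, Yu, Zhang, Lai and Oh~\cite{Chen} conjectured it for any number of parties in the no-signalling model, and proved it for symmetric states of qubits. In the same model, Yu and Oh~\cite{YO} proved it for three qubits, and they treat three larger systems by a local projection onto qubits. Contreras-Tejada, Palazuelos and de Vicente~\cite{CPV} proved it for networks of bipartite pure states and for $n-1$ copies of any $n$-party state, and left the single-copy question open. Further special families are studied in~\cite{ACSA,CAA,MBA}. For Svetlichny's model, \cite{BBGP} reports a three-qubit state for which a numerical search with two settings found no violation. Genuinely entangled \emph{mixed} states with a bilocal model for all measurements are known~\cite{ADTA,Bowles}. We know of no earlier pure example.

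In this paper, we answer the question in all three models. The answer is yes in the time-ordered model, and hence in the no-signalling model, for one copy of any state of finite dimension (Theorem~\ref{thm:main}). The answer is no in Svetlichny's model (Theorem~\ref{thm:svet}).

Our starting point is an idea of Cai and Ihm~\cite{CI} from the complexity of Holant problems. To pass from tensors of arity $n-1$ to a tensor $F$ of arity $n$, they consider the whole linear space of contractions of $F$ by a vector. If every member of this space has a special form, closure under addition forces the members to be aligned. They then decide the remaining cases by the angles between the vectors that occur in decompositions. A pure state is a tensor, and a measurement outcome is a contraction, so the same plan makes sense for Bell experiments.

Let $e$ be a most likely outcome of party $1$. We follow the orbit of an outcome $u\perp e$ under the reduced density operator, and show that $u$ never occurs in the part of a time-ordered model that isolates party $1$. If the contraction $F_u$ is genuinely entangled for one such $u$, we finish by induction. This already fails for
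\[
2|000\rangle+|111\rangle \qquad\text{and}\qquad |100\rangle+|010\rangle+|001\rangle ,
\]
where $u=|1\rangle$ leaves a product state. But whenever it fails, $\{F_u:u\perp e\}$ is a linear space of product tensors, so its members have common factors. Near the zeros of these factors we find a single outcome that all cuts together cannot produce often enough. The construction depends on the angle between two gradient vectors.

For Svetlichny's model we use contractions in the other direction. When party $1$ holds a qubit, a measurement by all the other parties decomposes $F$ into vectors of $\C^2$, which form a weighted point set on the Bloch sphere. For a random state, every such point set is nearly uniform. We show that this suffices for an \emph{exact} local model.

Our proofs do not bound the number of settings needed in Theorem~\ref{thm:main}, and they leave open whether Svetlichny's version holds for exactly three parties.

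\section{Preliminaries}

\subsection{Definitions}

A \emph{state} of parties $1,\dots,n$ is a nonzero tensor $F\in\C^{d_1}\otimes\dots\otimes\C^{d_n}$, which we read as a multilinear form. We do not insist that $\|F\|=1$. If each party measures an orthonormal basis, the outcome $a=(a_1,\dots,a_n)$ has weight $|F(a)|^2$. (Thus an outcome is labelled by the conjugate of the usual ket.) We write $P_F$ for the table of these weights.

A \emph{cut} is a partition of the parties into two nonempty sides, and we name it by either side $S$. A state is \emph{irreducible} if it is not a tensor product across any cut. For $n\ge2$ this is genuine entanglement, and it forces all $d_i\ge 2$.

Fix finitely many measurements for each party, a cut $S$ and a linear order $\prec$ of the parties. An $(S,\prec)$-\emph{strategy} is a deterministic rule in which the output of each party depends only on its own setting and on the settings of earlier parties on its side.

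\begin{definition}
A nonnegative table $Q$ is \emph{$S$-ordered} if, for every order $\prec$, it is a nonnegative combination of $(S,\prec)$-strategies. A correlation is \emph{time-ordered bilocal} if it equals $\sum_S Q_S$ with each $Q_S$ being $S$-ordered. A state $F$ is time-ordered bilocal if $P_F$ is so for every finite choice of orthonormal bases.
\end{definition}

For three parties this is the class $K_2$ of~\cite[Appendix A]{BBGP}, which contains their class $T_2$. An $S$-ordered table is no-signalling, because any party can be placed last. Conversely, a product of no-signalling tables on the two sides of $S$ is $S$-ordered, by the chain rule for conditional probabilities. Mixtures of such products are the \emph{no-signalling bilocal} correlations, so these are time-ordered bilocal.

A unit vector $F$ has a \emph{Svetlichny model across the cut $\{1\}$} if there are a probability measure $\nu$ and conditional distributions $f_\lambda,r_\lambda$ such that the quantum probabilities are
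\[
P(i,k\mid Y,X)=\int f_\lambda(i\mid Y)\,r_\lambda(k\mid X)\,d\nu(\lambda).
\]
Here $Y$ is any POVM of party $1$, and $X$ is any tuple of POVMs of the other parties, with joint outcome $k$. POVMs have finitely many outcomes. It is enough to treat POVMs with elements of rank one, since the others are coarse-grainings of these.

\subsection{Notation}

We write $x\cdot y=\sum x_iy_i$ and $\ip{x}{y}=\bar x\cdot y$. Orthogonality refers to $\ip{\cdot}{\cdot}$. The \emph{contraction} $F_u$ is obtained by substituting $u$ for one argument, which is the first unless stated otherwise. The reduced density operator of that party is the operator $\rho\ge0$ with $\ip{v}{\rho u}=\ip{F_v}{F_u}$. A \emph{top vector} is a unit eigenvector for its largest eigenvalue.

The gradient $\nabla_jF(a)\in\C^{d_j}$ is defined by $F(a)=\nabla_jF(a)\cdot a_j$ and does not depend on $a_j$. The \emph{support} of $F$ at party $j$ is the span of all these gradients. Fixing all arguments except $i$ and $j$ gives a matrix $M_{ij}(a)$, with rows indexed by party $i$.

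\subsection{Known Theorems}

In an \emph{adaptive measurement} the parties measure one after another, each in an orthonormal basis that depends on the earlier outcomes. The possible sequences of outcomes, called \emph{leaves}, form an orthonormal product basis.

\begin{theorem}[Walgate, Short, Hardy and Vedral~\cite{WSHV}]\label{thm:walgate}
If $G$ and $H$ are orthogonal tensors, then for any order of the parties there is an adaptive measurement with $G(r)H(r)=0$ at every leaf $r$.
\end{theorem}

No ancilla is needed. The form $(v,w)\mapsto\ip{G_v}{H_w}$ has trace zero, so it has zero diagonal in some orthonormal basis~\cite{Fill}, and one recurses.

Let $\sigma$ be the uniform probability measure on the sphere $S^2$. For $g\in\R^3$ and $z\in S^2$ put $q_g(z)=(1+g\cdot z)/2$. For $g\in S^2$ this equals $|g+z|^2/4$.

\begin{theorem}[Kochen and Specker~\cite{KS}]\label{thm:ks}
For $g,z\in S^2$, $\;q_g(z)=4\int (g\cdot\lambda)_+\,\one[z\cdot\lambda>0]\,d\sigma(\lambda)$.
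\end{theorem}

We use three standard estimates.
\begin{itemize}
\item (L\'evy~\cite{Ledoux}.) An $L$-Lipschitz function on the unit sphere of $\C^N$ deviates from its mean by more than $\eps$ with probability at most $2e^{-cN\eps^2/L^2}$, where $c>0$ is absolute.
\item A subset of the ball of radius $R$ in a real normed space of dimension $N$ has a $\gamma$-net of size at most $(1+2R/\gamma)^N$.
\item (Matrix Chernoff bound~\cite{Tropp}.) If independent positive semidefinite $d\times d$ matrices have norms at most $R$ and their sum has mean $I$, then the sum has norm above $2$ with probability at most $d(e/4)^{1/R}$.
\end{itemize}

\subsection{Miscellaneous}

\begin{proposition}\label{prop:global}
If $F$ is time-ordered bilocal, then $P_F=\sum_SQ_S$ for tables $Q_S$ defined on \emph{all} orthonormal bases, whose restrictions to finitely many bases are $S$-ordered. Fixing a basis and an outcome for each party of a set $K$ turns $Q_S$ into an $(S\setminus K)$-ordered table, provided neither side of $S$ lies in $K$.
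\end{proposition}
\begin{proof}
All entries lie in $[0,\|F\|^2]$. For a finite choice of bases the required conditions are closed, since a finitely generated cone is closed. They have the finite intersection property by hypothesis, so Tychonoff's theorem gives the first claim. For the second, use an order in which $K$ comes first, and keep the strategies that give the prescribed outcomes.
\end{proof}

A polynomial factor of a multilinear form is a multilinear form in a subset of the parties. So irreducibility of a state is irreducibility of a polynomial, and every state factors uniquely as $\alpha=\bigotimes_C\alpha_C$ into irreducible states on disjoint \emph{blocks} $C$. Let $Z_C$ be the zero set of $\alpha_C$ in $\prod_{i\in C}\C^{d_i}$ and let $Z=\prod_CZ_C$. For $j\in C$ put $h_j=\nabla_j\alpha_C$. A point $b\in Z$ is \emph{regular} if $b_j\ne0$ and $h_j(b)\neq0$ for all $j$.

\begin{proposition}\label{prop:zero}
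Suppose all $d_i\ge2$. The variety $Z$ is irreducible, and its regular points form a nonempty Zariski open subset. For a set $J$ of blocks, no nonzero element of $\bigotimes_{C\in J}\alpha_C^\perp$ vanishes identically on $\prod_{C\in J}Z_C$.
\end{proposition}
\begin{proof}
Each $Z_C$ is an irreducible hypersurface, and a polynomial vanishing on it is divisible by $\alpha_C$. The coordinates of $h_j$ do not involve $b_j$, and they are not all zero, so they are not all divisible by $\alpha_C$. Neither are the coordinates of $b_j$, as $d_j\ge2$. Finally, restriction to $Z_C$ is injective on $\alpha_C^\perp$, and a tensor product of injective linear maps is injective.
\end{proof}

We recall that a nonempty Zariski open subset of an irreducible complex variety is dense in the Euclidean topology.

\section{Statement of the Theorems}

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $F\in\C^{d_1}\otimes\dots\otimes\C^{d_n}$ be irreducible. Then there are finitely many orthonormal bases for each party whose correlation is not time-ordered bilocal. In particular it is not no-signalling bilocal.
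\end{theorem}

A reducible state is clearly no-signalling bilocal. So in both models genuine entanglement and genuine nonlocality are equivalent for pure states.

\begin{theorem}\label{thm:svet}
Let $F$ be a uniformly random unit vector in
\begin{enumerate}
\item[(a)] $(\C^2)^{\otimes n}$ with $n\to\infty$, or
\item[(b)] $\C^2\otimes\C^d\otimes\C^d\otimes\C^d$ with $d\to\infty$.
\end{enumerate}
With probability tending to $1$, $F$ is irreducible and has a Svetlichny model across the cut $\{1\}$ for all POVMs.
\end{theorem}

The contrast has a geometric explanation. Suppose party $1$ holds a qubit. By Theorem~\ref{thm:walgate}, the other parties can steer it onto just two points of the Bloch sphere, if they measure adaptively. A time-ordered strategy must give an answer to each adaptive measurement, and this is what we exploit. A Svetlichny strategy receives all the settings of a group at once. It need only answer non-adaptive measurements, and for a random state these all spread the qubit over the whole sphere.

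\section{Locality}

In this section, we prove Theorem~\ref{thm:svet}.

A rank-one qubit POVM is a list $Y=(s_i,z_i)$ with $s_i>0$, $z_i\in S^2$, $\sum s_i=2$ and $\sum s_iz_i=0$. On the pure state with Bloch vector $g$, outcome $i$ has probability $s_iq_g(z_i)$. An \emph{ensemble} is a finite list $(p_k,g_k)$ with $p_k>0$ and $g_k\in S^2$, which we also view as the measure $\sum p_k\delta_{g_k}$. A \emph{response} of mass $m>0$ assigns to each $Y$ a nonnegative vector $f(Y)$, indexed by its outcomes, with sum $m$.

\begin{definition}
A family $\mathcal E$ of ensembles is \emph{simulable} if there is one finite measure $\nu$ on responses with the following property. For every $(p_k,g_k)\in\mathcal E$ there is a splitting $\nu=\sum_k\nu_k$ into nonnegative measures such that $\int f(Y)_i\,d\nu_k(f)=p_ks_iq_{g_k}(z_i)$ for all $k$, $Y$ and $i$.
\end{definition}

Each tuple $X$ of rank-one POVMs of parties $2,\dots,n$ leaves party $1$ in an ensemble $\mu_X$ of total mass $1$. If $\{\mu_X\}$ is simulable, we obtain a Svetlichny model: normalize each response, reweight $\nu$ by the masses, and let $r(k\mid X)=d\nu_k/d\nu$.

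\subsection{Two Caps}

Put $\delta=10^{-5}$ and $r=\delta^2/6$. A \emph{cap} is the set of points of $S^2$ within distance $r$ of its center.

The difficulty is that $q_g$ vanishes at $-g$, and this zero has to be reproduced exactly. Near it we draw hemispheres from a fixed stock by rejection sampling, as in detection loophole models~\cite{GiGi}. The rejected hemispheres cannot be discarded, so we hand them to the outcomes in a second cap. To normalize responses to POVMs we use a default outcome, a device also found in~\cite{Barrett}.

\begin{lemma}\label{lem:caps}
Let $G_1,G_2$ be caps whose centers satisfy $|c_1\cdot c_2|\le1/2$. Fix $w_1,w_2>0$ with $1/2\le w_1/w_2\le2$, and $m_1,m_2\in\R^3$. The family of all ensembles $\mu_1+\mu_2$, where $\mu_\ell$ is supported in $G_\ell$ and has mass $w_\ell$ and first moment $m_\ell$, is simulable.
\end{lemma}
\begin{proof}
Let $\ell'=3-\ell$, and let $\pi_\ell=\{z\in S^2:|z+c_\ell|\le\delta\}$. Let $c$ be the unit vector along $c_1+c_2$, so that $c\cdot c_\ell\ge1/2$. Put $W=\{z:z\cdot c\ge-1/4\}$. On $W$ we have $|z+c_\ell|\ge1/4$, and so $q_{c_\ell}\ge1/64$. For any $Y$, the identity $\sum s_iz_i\cdot c=0$ shows that $s_W=\sum_{z_i\in W}s_i$ is at least $2/5$. Define the default distribution $\tau_i=s_i\one_W(z_i)/s_W\le\frac52s_i$.

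For $m\in\R$ and $\phi:S^2\to\R$ put
\[
R(m,\phi)(Y)_i=s_i\phi(z_i)+\Big(m-\sum_js_j\phi(z_j)\Big)\tau_i .
\]
This is linear in $(m,\phi)$, its entries sum to $m$, and $R(1,q_g)(Y)_i=s_iq_g(z_i)$. It is nonnegative under either of the following conditions.
\begin{enumerate}
\item[(i)] $0\le\phi\le m/2$.
\item[(ii)] $\phi\ge0$, $|m-1|\le10^{-3}$, and $\|\phi-q_{c_\ell}\|_\infty\le10^{-3}$ for some $\ell$.
\end{enumerate}
Under (i) the bracket is nonnegative. Under (ii) it is at least $-3\cdot10^{-3}$, so the entries with $z_i\in W$ are at least $s_i(1/64-8.5\cdot10^{-3})>0$. The other entries have $\tau_i=0$.

\emph{Hemispheres.} For $\lambda\in S^2$ let $I_{\ell,\lambda}=R(2,\one_{\pi_\ell}\one[z\cdot\lambda>0])$. This is a response by (i). Let $\kappa_g(\lambda)=4\min\{(g\cdot\lambda)_+,2\delta\}$. Its integral $\kappa\le8\delta$ does not depend on $g\in S^2$. If $g\in G_\ell$, $z\in\pi_\ell$ and $z\cdot\lambda>0$, then $g\cdot\lambda<|g+z|\le2\delta$. Hence by Theorem~\ref{thm:ks},
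\begin{equation}\label{eq:hemi}
\int\kappa_g(\lambda)I_{\ell,\lambda}\,d\sigma(\lambda)=R(2\kappa,\one_{\pi_\ell}q_g)\qquad(g\in G_\ell).
\end{equation}
We put the responses $I_{\ell,\lambda}$ into $\nu$ with density $8\delta w_\ell$ relative to $\sigma$. Each outcome $k$ of $\mu_\ell$ takes the density $p_k\kappa_{g_k}$. The leftover density is nonnegative, and by~\eqref{eq:hemi} its total response is $R(M_\ell,D_\ell)$, where
\[
M_\ell=2w_\ell(8\delta-\kappa),\qquad D_\ell(z)=\one_{\pi_\ell}(z)\Big(4\delta w_\ell-\frac{w_\ell+m_\ell\cdot z}{2}\Big).
\]
These do not depend on the ensemble, and $0\le M_\ell\le16\delta w_\ell$, $0\le D_\ell\le4\delta w_\ell$. Each outcome $k$ of $\mu_{\ell'}$ takes the fraction $p_k/w_{\ell'}$ of the leftover.

\emph{The remaining responses.} Let $v_{\ell,1},\dots,v_{\ell,4}\in\R^3$ be the vertices of a regular tetrahedron with center $c_\ell$ and inradius $r$. It contains $G_\ell$, and $|v_{\ell,a}-c_\ell|=3r$. Put
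\[
T_{\ell,a}=R\Big(1-2\kappa-\frac{M_{\ell'}}{w_\ell},\ (1-\one_{\pi_\ell})\,q_{v_{\ell,a}}-\frac{D_{\ell'}}{w_\ell}\Big).
\]
We check (ii). Outside $\pi_\ell$ we have $q_{v_{\ell,a}}\ge\delta^2/4-3r/2=0$. The set $\pi_{\ell'}$ is disjoint from $\pi_\ell$ because $|c_1-c_2|\ge1$, and on it $q_{v_{\ell,a}}\ge1/8>8\delta\ge D_{\ell'}/w_\ell$. The mass is within $48\delta$ of $1$, and the function is within $\delta^2/4+8\delta$ of $q_{c_\ell}$.

Let $\theta_{\ell,a}(g)\ge0$ be the barycentric coordinates of $g\in G_\ell$. Outcome $k$ of $\mu_\ell$ takes the weight $p_k\theta_{\ell,a}(g_k)$ of $T_{\ell,a}$. Since $\theta_{\ell,a}$ is affine, the total weight taken depends only on $w_\ell$ and $m_\ell$. We give $T_{\ell,a}$ this weight in $\nu$.

Now $\nu$ is independent of the ensemble and has been distributed completely. By linearity of $R$, the three shares of an outcome $k$ add up to $p_kR(1,q_{g_k})$.
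\end{proof}

\subsection{Nearly Uniform Ensembles}

\begin{lemma}\label{lem:uniform}
There are $\eps>0$ and a finite set $\Phi$ of smooth functions on $S^2$ with the following property. Let $\mathcal E$ be a family of ensembles of mass $1$ with a common first moment. If $|\int\phi\,d\mu-\int\phi\,d\sigma|\le\eps$ for all $\mu\in\mathcal E$ and $\phi\in\Phi$, then $\mathcal E$ is simulable.
\end{lemma}
\begin{proof}
Let $\phi_1,\dots,\phi_N$ be a smooth partition of unity, with $\phi_j\neq0$ supported in a cap of center $c_j$. Write $\hat g=(1,g)\in\R^4$. Let $\Phi$ consist of the entries of all $\phi_j\hat g$ and all $\phi_j\phi_l\hat g\hat g^{\mathsf T}$.

For a measure $\mu$ define an operator on $(\R^4)^N$ by
\[
(L_\mu x)_j=\sum_l\int\phi_j\phi_l\,\big((x_j-x_l)\cdot\hat g\big)\,\hat g\,d\mu .
\]
It maps into $H=\{x:\sum_jx_j=0\}$. Its quadratic form is $\frac12\sum_{j,l}\int\phi_j\phi_l((x_j-x_l)\cdot\hat g)^2d\mu$. For $\mu=\sigma$ this vanishes only if $x_j=x_l$ whenever $\phi_j\phi_l\ne0$, hence only if all $x_j$ are equal, because $S^2$ is connected. So $L_\sigma$ is positive definite on $H$. For small $\eps$ the operators $L_\mu$, $\mu\in\mathcal E$, have uniformly bounded inverses on $H$.

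Fix $\mu_0\in\mathcal E$ and put $t_j=\int\phi_j\hat g\,d\mu_0$. For $\mu\in\mathcal E$ the vector $(t_j-\int\phi_j\hat g\,d\mu)_j$ lies in $H$ and is $O(\eps)$. So it equals $L_\mu x$ for some $x=O(\eps)$. Put
\[
\theta_j=\phi_j\Big(1+\sum_l\phi_l\,(x_j-x_l)\cdot\hat g\Big).
\]
For small $\eps$ these functions are nonnegative. They sum to $1$, and $\int\theta_j\hat g\,d\mu=t_j$. Thus $\theta_j\mu$ is supported in a fixed cap, with mass and first moment independent of $\mu$.

Let $(g,g')$ be a uniformly random pair of perpendicular unit vectors, and put $\gamma_{jl}=\mathbb E\,\phi_j(g)\phi_l(g')$ and $\sigma_j=\int\phi_j\,d\sigma$. Then $\gamma$ is symmetric, $\sum_l\gamma_{jl}=\sigma_j$, and $\gamma_{jl}>0$ implies $|c_j\cdot c_l|\le2r$. We have
\[
\mu=\sum_{j,l}\frac{\gamma_{jl}}2\Big(\frac{\theta_j\mu}{\sigma_j}+\frac{\theta_l\mu}{\sigma_l}\Big).
\]
For small $\eps$ each $\theta_j\mu/\sigma_j$ has mass in $[3/4,3/2]$. So each nonzero summand ranges over a family covered by Lemma~\ref{lem:caps}. Adding the corresponding measures $\nu$ and their splittings proves the lemma.
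\end{proof}

\subsection{Random States}

\begin{proof}[Proof of Theorem~\ref{thm:svet}]
The state is irreducible almost surely. The ensembles $\mu_X$ have a common first moment, namely the Bloch vector of party $1$. By Lemma~\ref{lem:uniform} it suffices to show that $\sup_X|\int\phi\,d\mu_X|\to0$ in probability, for each fixed smooth $\phi$ with $\int\phi\,d\sigma=0$. Constants below may depend on $\phi$.

For $x\in\C^2\setminus\{0\}$ with Bloch vector $g$, put $\Psi(x)=\|x\|^2\phi(g)$, and put $\Psi(0)=0$. By homogeneity, $|\Psi(x)-\Psi(x')|\le C(\|x\|+\|x'\|)\|x-x'\|$. For matrices $U=(U_2,\dots,U_n)$ let $x_k\in\C^2$ be the components of $x=(I\otimes U_2\otimes\dots\otimes U_n)F$, and put $S(U,F)=\sum_k\Psi(x_k)$. A rank-one POVM is given by the rows of an isometry, and for isometries $S(U,F)=\int\phi\,d\mu_X$. By Cauchy--Schwarz,
\begin{equation}\label{eq:lip}
|S(U,F)-S(U',F')|\le C(\|x\|+\|x'\|)\|x-x'\|.
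\end{equation}
The law of each $x_k$ is invariant under the unitary group of $\C^2$, so $\mathbb E\,S(U,F)=0$. If $\prod\|U_i\|\le3$, then~\eqref{eq:lip} and L\'evy's inequality give, for fixed $\eps>0$,
\begin{equation}\label{eq:levy}
\Pr\big[|S(U,F)|>\eps\big]\le2e^{-c\eps^2D},\qquad D=d_2\cdots d_n .
\end{equation}
Note also that if the rows of one $U_i$ are multiplied by numbers $\sqrt{t_k}$, then $S$ is linear in $(t_k)$.

(a) For a rank-one qubit POVM $(E_k)$, the polytope $\{t\ge0:\sum t_kE_k=I\}$ has vertices with at most four nonzero coordinates. By linearity it suffices to consider $4\times2$ isometries. Take an $(\eps/n)$-net of them for each party. There are $e^{O(n\log n)}$ tuples from the nets, and by~\eqref{eq:lip} they approximate every $S(U,F)$ within $O(\eps)$. Since $D=2^{n-1}$, a union bound with~\eqref{eq:levy} finishes this case.

(b) Given isometries $U_2,U_3,U_4$, form $\tilde U_i$ from $m=\lceil13d\ln d\rceil$ independent rows of $U_i$. A row $v$ is chosen with probability $\|v\|^2/d$ and rescaled to norm $\sqrt{d/m}$. Then $\mathbb E\,\tilde U_i^*\tilde U_i=I$, and by linearity $\mathbb E\,S(\tilde U,F)=S(U,F)$, where the expectations are over the sampling. The matrix Chernoff bound gives $\|\tilde U_i\|^2\le2$ except with probability $d^{-4}$. We always have $\|\tilde U_i\|^2\le d$, and hence $|S(\tilde U,F)|=O(d^3)$. Therefore $|S(U,F)|$ is at most $O(1/d)$ plus the supremum of $|S(\cdot,F)|$ over triples of $m\times d$ matrices of norm at most $\sqrt2$. These triples have an $\eps$-net of size $e^{O(d^2\log d)}$. Since $D=d^3$, we conclude as before.
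\end{proof}

\section{Outline of Nonlocality}

The rest of the paper proves Theorem~\ref{thm:main}, by induction on $n$.

In Section~\ref{sec:one} we show that a party isolated by a time-ordered model always outputs its top vector. Applied to two parties, after conditioning on the others, this gives a number $\eta_{ij}(a)$. It bounds the fraction of the weight of an outcome $a$ that can come from cuts separating $i$ and $j$. Every cut separates the ends of some edge of a connected graph. So it is enough to find a connected graph on which the numbers $\eta_{ij}(a)$ have sum less than $1$.

In Section~\ref{sec:subspace} we study the space of contractions $F_u$ with $u$ orthogonal to a top vector $e$. If it has an irreducible member, the induction hypothesis applies. Otherwise a typical member $\alpha$ has several blocks, and all but at most one of its factors are common to the whole space.

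In Section~\ref{sec:reducible} we construct the outcome and the graph in this situation. There are four cases. They depend on whether $\beta=F_e$ vanishes on the common zeros of the factors of $\alpha$, and on the extent to which the gradients of these factors are orthogonal to those of $\beta$.

\section{A Single Party and a Pair of Parties}\label{sec:one}

The first lemma combines Theorem~\ref{thm:walgate} with a chain of measurements, in the manner of the ladder and chained Bell arguments of~\cite{BBDH,BKP}. For related bounds on the local part of a bipartite pure state, see~\cite{PBG,RLKAA}.

\begin{lemma}\label{lem:top}
Let $F$ be a state of at least two parties, and let $f$ be a top vector of party $j$. Let $Q\le P_F$ be a $\{j\}$-ordered table defined on all bases. In any basis of party $j$ containing $f$, every outcome $u\ne f$ has marginal weight $Q(u)=0$.
\end{lemma}
\begin{proof}
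Contractions and $\rho$ refer to party $j$. We may assume $F_u\ne0$. Let $\angle(v,w)=\arccos|\ip vw|$ for unit vectors. Since $f$ is a top vector, applying $\rho$ and normalizing does not increase the angle to $f$.

Fix $N$ and put $u_0=u$. Obtain $u_{k+1}$ by rotating $\rho u_k/\|\rho u_k\|$ toward the line $\C f$ through the angle $\pi/(2N)$, stopping if it reaches this line. For $k\ge1$ we have $\ip f{u_k}\ne0$, so $\rho u_k\ne0$. Also $u_N=f$ up to a phase. Choose bases $X_k\ni u_k$, where $X_0=X_N$ is the given basis.

For each $k<N$ and $w\in X_{k+1}$, write $F_w=cF_{u_k}+G$ with $G\perp F_{u_k}$. Apply Theorem~\ref{thm:walgate} to $F_{u_k}$ and $G$, always using the same order of the other parties. Only finitely many bases have appeared. On them, write $Q$ as a nonnegative combination of strategies for this order.

A strategy determines an output of party $j$ in each $X_k$, and it determines one leaf of each adaptive measurement. Consider the strategies that output $u_k$ in $X_k$ and $w$ in $X_{k+1}$. Those with leaf $r$ have total weight at most $\min\{|F_{u_k}(r)|^2,|F_w(r)|^2\}$, because $Q\le P_F$. If $F_{u_k}(r)\ne0$, then $G(r)=0$ and $F_w(r)=cF_{u_k}(r)$. Summing over $r$, these strategies have weight at most
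\[
|c|^2\|F_{u_k}\|^2=\frac{|\ip w{\rho u_k}|^2}{\ip{u_k}{\rho u_k}} .
\]
Summing over $w\in X_{k+1}\setminus\{u_{k+1}\}$ gives at most
\[
\frac{\|\rho u_k\|^2}{\ip{u_k}{\rho u_k}}\,\sin^2\frac{\pi}{2N}\le\|\rho\|\frac{\pi^2}{4N^2}.
\]
A strategy that outputs $u_0$ in $X_0$ does not output $u_N$ in $X_N=X_0$. So for some $k$ it outputs $u_k$ and not $u_{k+1}$. Hence $Q(u)\le\|\rho\|\pi^2/(4N)$ for every $N$.
\end{proof}

A \emph{top direction} of a matrix is a unit eigenvector for the largest eigenvalue of $\sum_rrr^*$, where $r$ runs over the rows, written as columns. This operator does not depend on the orthonormal basis used to list the rows. For $F(a)\ne0$ and $i\ne j$ define
\[
\eta_{ij}(a)=\max_t\frac{|\ip t{\nabla_jF(a)}|^2\,\|a_j\|^2}{|F(a)|^2},
\]
where $t$ runs over the top directions of $M_{ij}(a)$. Rescaling any of the vectors $a_k$ does not change it.

The next lemma combines two-party tests that are conditioned on one common outcome, as in~\cite{Chen,CAA}.

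\begin{lemma}\label{lem:graph}
Let $F(a)\ne0$, and let $\Gamma$ be a set of pairs forming a connected graph on all the parties. If $\sum_{(i,j)\in\Gamma}\eta_{ij}(a)<1$, then $F$ is not time-ordered bilocal.
\end{lemma}
\begin{proof}
Normalize each $a_k$ and extend it to a basis. Suppose $P_F=\sum Q_S$ as in Proposition~\ref{prop:global}. For $(i,j)\in\Gamma$ let $Q$ be the sum of the $Q_S$ that separate $i$ and $j$. Fix the outcomes $a_k$ for $k\ne i,j$. This gives a $\{j\}$-ordered table bounded by the table of the state $M_{ij}(a)$. If $t$ is a top direction of this matrix, then $\bar t$ is a top vector of party $j$. By no-signalling and Lemma~\ref{lem:top}, the marginal weight $Q(a_{-j})$ equals the weight of $a_{-j}$ together with the outcome $\bar t$. Hence
\[
Q(a)\le Q(a_{-j})\le|\nabla_jF(a)\cdot\bar t|^2\le\eta_{ij}(a)|F(a)|^2 .
\]
Every cut separates some pair of $\Gamma$, so $|F(a)|^2=\sum_SQ_S(a)<|F(a)|^2$, a contradiction.
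\end{proof}

\begin{lemma}\label{lem:limit}
Consider a sequence of points $a$ with $F(a)\ne0$, and a fixed vector $h\ne0$. Suppose that scalar multiples of $M_{ij}(a)$ converge to a nonzero matrix whose rows are multiples of $h$. Suppose also that $g=\nabla_jF(a)\|a_j\|/F(a)$ is bounded and $\ip hg\to0$. Then $\eta_{ij}(a)\to0$.
\end{lemma}
\begin{proof}
The top directions converge to $h/\|h\|$ up to phase.
\end{proof}

\section{Subspace of Contractions}\label{sec:subspace}

The following lemma plays the role of the lemmas on subspaces of signatures in~\cite{CI}.

\begin{lemma}\label{lem:subspace}
Let $L\ne0$ be a linear space of tensors on at least two parties, with no irreducible member. Then
\[
L=\Big(\bigotimes_C\alpha_C\Big)\otimes L',
\]
where the $\alpha_C$ are one or more irreducible states on disjoint blocks, and $L'$ is a space of tensors on the set $B^*$ of remaining parties. Either $B^*=\emptyset$ and $L'=\C$, or the irreducible members of $L'$ form a nonempty Zariski open set.
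\end{lemma}
\begin{proof}
Let the $\alpha_C$ be the irreducible factors that divide every member of $L$. Suppose $B^*\neq\emptyset$ and $L'$ has no irreducible member. Then $L'$ is covered by finitely many closed sets, one for each cut of $B^*$, consisting of the tensors of rank at most one across that cut. So it lies in one of them.

The sum $x\otimes y+x'\otimes y'$ has rank two unless $x\parallel x'$ or $y\parallel y'$. Thus, if two nonzero members of $L'$ have nonparallel left factors, they have a common right factor $y$. Every other nonzero member has a left factor not parallel to one of these two, so it has the right factor $y$ as well. Hence $L'$ has a common left or right factor, contrary to the choice of the $\alpha_C$. Finally there is at least one $\alpha_C$, since otherwise $L=L'$.
\end{proof}

In this section and the next, $F$ is irreducible, $n\ge3$, and $e$ is a top vector of party $1$. We put
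\[
\beta=F_e,\qquad L=\{F_u:u\perp e\},\qquad k_j=\nabla_j\beta .
\]
The space $L$ is nonzero, since $F$ does not factor across $\{1\}$. We assume that $L$ has no irreducible member, and apply Lemma~\ref{lem:subspace}. Its blocks $C$ are called \emph{common}.

A vector $u\perp e$ is \emph{admissible} if $F_u\ne0$ and, when $B^*\ne\emptyset$, its factor in $L'$ is irreducible. Admissible vectors are dense in $e^\perp$. For such $u$ we write $\alpha=F_u=\bigotimes_C\alpha_C$, now including the block $B^*$ if it is nonempty. There are $m\ge2$ blocks, and at most one is not common. The notation $Z_C$, $Z$ and $h_j$ refers to this factorization. Note that $\ip\alpha\beta=\ip u{\rho e}=0$.

Let $\Pi_j$ be the orthogonal projection onto the support of $\alpha$ at party $j$, acting on that index of a tensor. This support is the span of the vectors $h_j(a)$.

\begin{lemma}\label{lem:orth}
Let $u$ be admissible.
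\begin{enumerate}
\item[(1)] If $\Pi_j\beta\ne0$, then $\ip{h_j(a)}{k_j(a)}\ne0$ for a dense set of points $a$.
\end{enumerate}
Suppose in addition that $\ip{h_j}{k_j}$ vanishes on $Z$ for every $j\ge2$.
\begin{enumerate}
\item[(2)] If $m=2$, then $\Pi_j\beta=0$ for every $j\ge2$.
\item[(3)] If $\Pi_l\beta=0$ for all $l$ in common blocks, then $\Pi_j\beta=0$ for every $j\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A polynomial $\Theta$ with $\Theta(\bar a,a)=0$ on an open set is the zero polynomial. So if $\ip{h_j(a)}{k_j(a)}$ vanishes on an open set, then $\ip{h_j(a')}{k_j(a)}=0$ for all $a,a'$. This says $\Pi_j\beta=0$, and proves (1).

Now let $j$ lie in the block $A$. Neither $h_j$ nor $k_j$ depends on $a_j$, and every choice of $a_{A\setminus j}$ extends to a point of $Z_A$. Applying the same argument to the variables $a_{A\setminus j}$ gives
\begin{equation}\label{eq:vanish}
(\Pi_j\beta)(a)=0\quad\text{whenever }a_C\in Z_C\text{ for all }C\ne A.
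\end{equation}

(2) Let the blocks be $A\ni j$ and $B\ni i$. By~\eqref{eq:vanish}, $\alpha_B$ divides $\Pi_j\beta$ and $\alpha_A$ divides $\Pi_i\beta$. Since $\Pi_i$ fixes $\alpha_B$ and $\Pi_j$ fixes $\alpha_A$, we get $\Pi_j\beta=\Pi_i\Pi_j\beta=\Pi_i\beta$. This tensor is divisible by both factors, so it equals $c\alpha$. Then $c\|\alpha\|^2=\ip\alpha{\Pi_j\beta}=\ip\alpha\beta=0$.

(3) Let $j\in B^*$ and let $a$ be arbitrary. In each common block $C$ choose a party $l$, and replace $a_l$ by $(I-\Pi_l)^{\mathsf T}a_l$. This puts $a_C$ in $Z_C$. It does not change the value of $\Pi_j\beta$, because $\Pi_l\beta=0$. So that value is zero by~\eqref{eq:vanish}.
\end{proof}

\section{Reducible Contractions}\label{sec:reducible}

Each of the four subsections below produces a point and a graph satisfying the hypothesis of Lemma~\ref{lem:graph}.

\subsection{The Vanishing Case}

\begin{lemma}\label{lem:case1}
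If $\beta$ vanishes on $Z$ for some admissible $u$, then $F$ is not time-ordered bilocal.
\end{lemma}
\begin{proof}
Split the space of tensors on each block as $\C\alpha_C\oplus\alpha_C^\perp$. This gives an expansion over sets $J$ of blocks,
\begin{equation}\label{eq:expand}
F=\sum_JF^J\otimes\bigotimes_{C\notin J}\alpha_C,\qquad F^J\in\C^{d_1}\otimes\bigotimes_{C\in J}\alpha_C^\perp .
\end{equation}
Every member of $L$ vanishes on $Z$, since there is a common block, and so does $\beta$. By Proposition~\ref{prop:zero}, $F^J=0$ when $J$ is the set of all blocks. Every block $C$ belongs to some $J$ with $F^J\ne0$, since otherwise $\alpha_C$ would divide $F$.

\emph{Weights.} Start with $w_C=1/m$, and increase the weights one at a time as far as the constraints $w(J)=\sum_{C\in J}w_C\le1$, for $F^J\ne0$, permit. Call $J$ \emph{tight} if $F^J\ne0$ and $w(J)=1$. At the end every block is in a tight set. By Proposition~\ref{prop:zero} we can choose a regular $b\in Z$ and $v\in\C^{d_1}$ such that $c_J=F^J(v,b)\ne0$ for every tight $J$. Put
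\[
p(\xi)=1+\sum_{J\text{ tight}}c_J\prod_{C\in J}\xi_C .
\]

Choose a block $A$ for which the family of tight sets containing $A$ is minimal under inclusion. Choose a tight set $J^*\ni A$ and a block $B\notin J^*$. By minimality, some tight set contains $B$ but not $A$. Therefore
\[
p=p_{00}+p_{10}\xi_A+p_{01}\xi_B+p_{11}\xi_A\xi_B,
\]
where $p_{00},p_{10},p_{01}$ are nonzero polynomials in the other variables.

We say that $A$ \emph{sees} a block $C$ if some tight set contains $C$ but not $A$, and likewise for $B$. Then $A$ sees $B$. If $A$ does not see $C$, then by minimality $C$ and $A$ lie in the same tight sets. In particular $C\in J^*$, so $B$ sees $C$. This includes $C=A$.

\emph{A point for $p$.} We claim that there is a point $\xi$, with nonzero coordinates, at which $p_{10}p_{01}\neq0$, $\,p\ne0$, $\,p|_{\xi_A=0}=p|_{\xi_B=0}=0$, and
\begin{equation}\label{eq:see}
p|_{\xi_A=\xi_C=0}\ne0\text{ if $A$ sees $C$},\qquad p|_{\xi_B=\xi_C=0}\ne0\text{ if $B$ sees $C$}.
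\end{equation}
Take the other variables generic, and put $\xi_B=-p_{00}/p_{01}$ and $\xi_A=-p_{00}/p_{10}$. The two equations hold, and $p=p_{00}\Delta/(p_{10}p_{01})$ with $\Delta=p_{00}p_{11}-p_{10}p_{01}$. Give $\xi_C$ the weighted degree $w_C$. The part of $\Delta\xi_A\xi_B$ of degree $1$ is $p_{11}\xi_A\xi_B$, so $\Delta\ne0$ if $p_{11}\ne0$. If $p_{11}=0$, then $\Delta=-p_{10}p_{01}\ne0$.

For~\eqref{eq:see}, note that $q=p|_{\xi_A=0}$ is irreducible. Indeed, two nonconstant factors would involve disjoint variables and have nonzero constant terms. Their product would have terms of two different positive degrees, whereas $q-1$ is homogeneous. As the generic variables vary, our point ranges over a dense subset of the hypersurface $q=0$. If $A$ sees $C$, then $q$ involves $\xi_C$, so it does not divide the nonzero polynomial $q|_{\xi_C=0}$. This gives the first half of~\eqref{eq:see}, and the second half is the same.

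\emph{The outcomes.} In each block choose a party $j_C$, and put $s_C=\overline{h_{j_C}(b)}/\|h_{j_C}(b)\|^2$. For small $\eps>0$ let
\[
a_1=u+\eps v,\qquad a_{j_C}=s_C+\eps^{-w_C}\xi_C\,b_{j_C},\qquad a_i=b_i\text{ for all other }i.
\]
Then $\alpha_C(a_C)=1$, so $F(a)=1+\eps\sum_JF^J(v,a)$. This is a multi-affine polynomial $p_\eps(\xi)$ whose coefficients tend to those of $p$. Keep the generic variables fixed. Adjust $\xi_B$ so that $p_\eps|_{\xi_A=0}=0$, and adjust $\xi_A$ so that $p_\eps|_{\xi_B=0}=0$. The adjusted values converge to the original ones, so $F(a)$ has a nonzero limit.

Let $j=j_A$ and $h=h_j(b)$. The equation $p_\eps|_{\xi_A=0}=0$ says that $\ip h{\nabla_jF(a)}=0$. In~\eqref{eq:expand}, the terms with $A\notin J$ contribute multiples of $h$ to $\nabla_jF(a)$. The terms with $A\in J$ contribute only through the summand $\eps v$ of $a_1$, and their contribution is $O(\eps^{1-w(J)+w_A})=O(\eps^{w_A})$. Since the sum is orthogonal to $h$, it is $O(\eps^{w_A})$. As $\|a_j\|=O(\eps^{-w_A})$, the vector $g$ of Lemma~\ref{lem:limit} is bounded and orthogonal to $h$.

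Let $i$ lie in a block $C$ that $A$ sees. If $i\ne j_C$, divide $a_{j_C}$ by $\eps^{-w_C}\xi_C$, so that it tends to $b_{j_C}$. This only rescales $M_{ij}(a)$. Now the terms of~\eqref{eq:expand} with $A\in J$ or $C\in J$ contribute $O(\eps^{1-w(J\setminus\{A,C\})})=o(1)$ to $M_{ij}(a)$. Hence
\[
M_{ij}(a)\to p|_{\xi_A=\xi_C=0}\;h_i(b)\otimes h\ne0 .
\]
For party $1$, the row of $\eps M_{1j}(a)$ belonging to a vector $v'$ tends to
\[
\Big(\sum_{J\text{ tight},\,A\notin J}F^J(v',b)\prod_{C\in J}\xi_C\Big)h .
\]
For $v'=v$ the coefficient is $p|_{\xi_A=0}-1=-1$. So Lemma~\ref{lem:limit} gives $\eta_{ij_A}(a)\to0$ for $i=1$ and for all $i$ in blocks that $A$ sees. In the same way $\eta_{ij_B}(a)\to0$ for all $i$ in blocks that $B$ sees. These pairs form a connected graph, and Lemma~\ref{lem:graph} applies for small $\eps$.
\end{proof}

\subsection{The Oblique Case}

We first make an estimate that is used twice. Let $b\in Z$ be regular with $\beta(b)\ne0$. Consider a sequence of points $a$ with $a_i\to b_i$ for $i\ge2$, and $a_1=u+ye$ with $y\ne0$. Put $z_C=\alpha_C(a_C)$ and $\zeta_A=\prod_{C\ne A}z_C$. For $j\in A$,
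\[
F(a)=z_A\zeta_A+y\beta(a),\qquad\nabla_jF(a)=\zeta_Ah_j(a)+yk_j(a).
\]
Define $c_j=-\ip{h_j(b)}{k_j(b)}/\|h_j(b)\|^2$ and $k_j^\perp=k_j(b)+c_jh_j(b)$. Thus $k_j^\perp$ is the component of $k_j(b)$ orthogonal to $h_j(b)$.

\begin{lemma}\label{lem:star}
Let $j\in A$. Suppose all $z_C$ are nonzero, $\zeta_A/y\to c_j$, and $yz_C/\zeta_A\to0$ for all $C\ne A$. Then $F(a)/y\to\beta(b)$, $\ \nabla_jF(a)/y\to k_j^\perp$, and $\eta_{ij}(a)\to0$ for every $i\notin A\cup\{1\}$.
\end{lemma}
\begin{proof}
The first two limits follow from the formulas above, as $z_A\to0$. For $i\in C\ne A$ we have $M_{ij}(a)=(\zeta_A/z_C)\,h_i(a)\otimes h_j(a)+O(y)$. So $(z_C/\zeta_A)M_{ij}(a)\to h_i(b)\otimes h_j(b)\ne0$, and Lemma~\ref{lem:limit} applies.
\end{proof}

\begin{lemma}\label{lem:case2}
Suppose that for some admissible $u$ and some $j$, neither $\beta$ nor $\ip{h_j}{k_j}$ vanishes identically on $Z$. Then $F$ is not time-ordered bilocal.
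\end{lemma}
\begin{proof}
Let $j\in A$. The set where $\beta\ne0$ is dense in $Z$, so there is $b\in Z$ at which both functions are nonzero. Write $h=h_j(b)$ and $k=k_j(b)$, and let $k^\perp$ be the component of $k$ orthogonal to $h$. It is nonzero, since $k^\perp\cdot b_j=\beta(b)$. Replace $b_j$ by $\overline{k^\perp}/\|k^\perp\|$. Then $b$ stays in $Z$, the vectors $h$ and $k$ do not change, and $\beta(b)=\|k^\perp\|$.

The row of $M_{1j}(b)$ belonging to $e$ is $k$. The row belonging to a vector $u'\perp e$ is a multiple of $h$. Indeed, it is zero if there is a common block other than $A$, and otherwise $A$ is common. So $\sum rr^*=kk^*+\gamma hh^*$ for some $\gamma\ge0$. This operator maps $k^\perp$ to $\|k^\perp\|^2k$, which is not parallel to $k^\perp$ because $\ip hk\ne0$. Hence no top direction $t$ of $M_{1j}(b)$ is parallel to $k^\perp$, and
\[
\eta^*(b):=\max_t\frac{|\ip t{k^\perp}|^2\|b_j\|^2}{|\beta(b)|^2}<1 .
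\]
A limit of top directions is a top direction of the limit matrix, so $\eta^*$ is upper semicontinuous near $b$. After a small perturbation within $Z$, we may therefore assume also that $b$ is regular.

Choose another block $B$ and $j'\in B$. By regularity, each $z_C$ can be given any small value by moving one vector of $b_C$ slightly. For small $\eps>0$ take
\[
z_B=(c_j+\sqrt\eps)\eps,\qquad z_A=(c_{j'}+\sqrt\eps)\eps,\qquad z_C=\eps\ \ (C\ne A,B),\qquad y=\eps^{m-1}.
\]
Then $\zeta_A/y=c_j+\sqrt\eps$ and $\zeta_B/y=c_{j'}+\sqrt\eps$. For small $\eps$ both have modulus at least $\sqrt\eps$, while all $z_C$ are $O(\eps)$. So Lemma~\ref{lem:star} applies to $j$ and to $j'$. It connects the parties $2,\dots,n$ by pairs with $\eta\to0$. Its first two limits also give $\limsup\eta_{1j}(a)\le\eta^*(b)<1$. Now apply Lemma~\ref{lem:graph}.
\end{proof}

\subsection{The Case of Orthogonality on $Z$}

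\begin{lemma}\label{lem:case3}
Let $u$ be admissible. Suppose that $\beta$ does not vanish identically on $Z$, that every $\ip{h_j}{k_j}$ does, and that $\Pi_l\beta\ne0$ for some $l$ in a common block $D$. Then $F$ is not time-ordered bilocal.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:orth}(2) we have $m\ge3$. Choose two blocks $A,B$ other than $D$, and a regular $b\in Z$ with $\beta(b)\ne0$. Here all $c_j$ are zero.

For small $\eps>0$ choose the vectors $a_i$, $i\ne1,l$, within $O(\eps)$ of $b_i$, so that $\eps<|z_C|<2\eps$ for all $C\ne D$ and $\ip{h_l(a)}{k_l(a)}\ne0$. This is possible by regularity and Lemma~\ref{lem:orth}(1). Write $h=h_l(a)$ and $k=k_l(a)$.

The row of $M_{1l}(a)$ belonging to $e$ is $k$, and $k\to k_l(b)\ne0$. The rows belonging to $e^\perp$ are multiples of $h$, because $D$ is common. They are $O(\eps)$, because there is a second common block. So $\sum rr^*=kk^*+\gamma hh^*$ with $\gamma\to0$. The top direction $t$ is then unique up to phase, and $|\ip tk|$ stays away from $0$. Moreover $\ip th\ne0$. Otherwise the eigenvector equation would make $t$ parallel to $k$, contradicting $\ip hk\ne0$.

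Thus $\theta=\ip th/\ip tk$ is nonzero and bounded. Put $y=-\zeta_D\theta$, and choose $a_l\to b_l$ so that $z_D=\eps^{3/2}\theta$. Then $\ip t{\nabla_lF(a)}=\zeta_D\ip th+y\ip tk=0$. Also
\[
\zeta_A=\zeta_Dz_D/z_A=-y\eps^{3/2}/z_A ,
\]
so $|\zeta_A/y|$ lies between $\sqrt\eps/2$ and $\sqrt\eps$, and the same holds for $\zeta_B$. All $z_C$ are $O(\eps)$. Hence Lemma~\ref{lem:star} applies to a party of $A$ and to a party of $B$. It shows that $F(a)\ne0$, and it connects $2,\dots,n$ by pairs with $\eta\to0$. Since $\eta_{1l}(a)=0$, Lemma~\ref{lem:graph} applies.
\end{proof}

\subsection{The Case of Orthogonal Supports}

\begin{lemma}\label{lem:case4}
Suppose that for every admissible $u$ and every $j\ge2$ we have $\Pi_j\beta=0$. Then $F$ is not time-ordered bilocal.
\end{lemma}
\begin{proof}
Let $\Lambda_j$ be the orthogonal projection onto the support of $\beta$ at party $j$. The hypothesis says that $\Lambda_jF_u=0$ for admissible $u$. By linearity this holds for all $u\perp e$.

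Choose $b$ with $\beta(b)\ne0$, and replace each $b_j$ by $\Lambda_j^{\mathsf T}b_j$. This does not change $\beta(b)$. Now every member of $L$ vanishes as soon as one of its arguments is the corresponding $b_j$. Choose $u\perp e$ and $c$ with $F_u(c)\ne0$. Put $a_1=u$ and $a_j=b_j+\eps c_j$ for $j\ge2$. Then $F(a)=\eps^{n-1}F_u(c)\ne0$.

The row of $M_{1j}(a)$ belonging to $e$ is $k_j(a)$, which tends to $k_j(b)\ne0$. The rows belonging to $e^\perp$ are orthogonal to it, and they are $O(\eps)$ because $n\ge3$. For small $\eps$ the top direction is therefore along $k_j(a)$. The vector $\nabla_jF(a)$ is the row belonging to $u$, so $\eta_{1j}(a)=0$ for every $j\ge2$. Apply Lemma~\ref{lem:graph}.
\end{proof}

\section{Proof of the Main Theorem}

\noindent\textbf{Theorem~\ref{thm:main}.} \emph{Let $n\ge2$ and let $F\in\C^{d_1}\otimes\dots\otimes\C^{d_n}$ be irreducible. Then there are finitely many orthonormal bases for each party whose correlation is not time-ordered bilocal. In particular it is not no-signalling bilocal.}

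\begin{proof}
We use induction on $n$. Suppose $F$ is time-ordered bilocal, and write $P_F=\sum_SQ_S$ as in Proposition~\ref{prop:global}. Let $e$ be a top vector of party $1$ and let $L=\{F_u:u\perp e\}$, which is nonzero. For a unit vector $u\perp e$, choose a basis containing $e$ and $u$. By Lemma~\ref{lem:top}, $Q_{\{1\}}(u)=0$.

If $n=2$, then $P_F=Q_{\{1\}}$, so $F_u=0$ for all $u\perp e$. This contradicts $L\ne0$.

Let $n\ge3$. Fixing the outcome $u$ gives $P_{F_u}=\sum_{S\ne\{1\}}Q_S(u,\cdot)$. By Proposition~\ref{prop:global}, each summand is ordered for a cut of the parties $2,\dots,n$. So every nonzero member of $L$ is time-ordered bilocal. By the induction hypothesis, $L$ has no irreducible member. We are now in the setting of Section~\ref{sec:subspace}, and one of the following holds.
\begin{enumerate}
\item For some admissible $u$, $\beta$ vanishes on $Z$. Lemma~\ref{lem:case1} gives a contradiction.
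\item Case 1 fails, and for some admissible $u$ and some $j$, $\ip{h_j}{k_j}$ does not vanish identically on $Z$. Lemma~\ref{lem:case2} gives a contradiction.
\item Cases 1 and 2 fail, and for some admissible $u$, $\Pi_l\beta\ne0$ for some $l$ in a common block. Lemma~\ref{lem:case3} gives a contradiction.
\item Cases 1, 2 and 3 fail. By Lemma~\ref{lem:orth}(3), $\Pi_j\beta=0$ for all admissible $u$ and all $j\ge2$. Lemma~\ref{lem:case4} gives a contradiction.
\end{enumerate}
Hence $F$ is not time-ordered bilocal, which by definition is witnessed by finitely many bases.
\end{proof}

\end{document}
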